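\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fp}{\mathbb{F}_p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dlog}{dlog}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
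\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Berger's list and the Bochner principle hold for Frobenius split varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pluridifferential forms on a normal projective globally $F$-split variety are the invariants of an algebraic holonomy group. We prove that this group is smooth and that, up to a unipotent kernel, its identity component is a product of special linear and symplectic groups in their standard representations. We also prove that all pluridifferential forms have constant coefficients in a single frame $\dlog z_1,\ldots,\dlog z_r$. There is no restriction on the dimension or the characteristic. As applications, we describe the minimal purely inseparable crepant covers, answer a question of Jovinelly, Lehmann and Riedl on general crepant covers, and show that smooth projective globally $F$-regular varieties have no symmetric differentials.
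\end{abstract}

\maketitle

\section{Introduction}

The geometry of a complex projective manifold with $c_1=0$ is governed by the holonomy group of a Ricci-flat metric. The Bochner principle identifies holomorphic tensors with the invariants of this group. Berger's classification \cite{Ber55} implies that its complexified identity component is a product of special linear and symplectic groups. These two facts explain why only abelian, Calabi--Yau and symplectic factors occur in the Beauville--Bogomolov decomposition (\cite{Bea83}). They were extended to klt varieties in \cite{GGK19}.

In characteristic $p$ there is no metric to work with. The natural setting is the class of globally $F$-split varieties, which contains the weakly ordinary $K$-trivial varieties. Earlier structure theorems mainly concern the flat part of their geometry. \cite{MS87} treats varieties with trivial tangent bundle, and \cite{PZ} splits off an abelian factor after a finite cover (see also \cite{Zha26}).

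Holonomy matters on the Fano side as well. Globally $F$-regular varieties can carry pluridifferential forms (\cite{Kol95}, \cite[Section 7]{JLR}). By \cite{JLR}, these forms are exactly the obstruction to very free curves in the smooth locus, and they come from purely inseparable crepant covers. This leaves the problem of determining which forms and which covers can occur.

\subsection{Main results}
Let $X$ be a normal projective globally $F$-split variety over an algebraically closed field $k$ of characteristic $p>0$. By \cite[Corollary 3.7]{JLR}, $T_X$ has a largest torsion-free quotient $Q_{max}$ with numerically trivial first Chern class. We write $\cN=Q_{max}^\vee$ and denote its rank by $r$. If $K_X$ is numerically trivial then $\cN$ is the whole reflexive cotangent sheaf. A globally $F$-regular variety is superior in the sense of \cite{JLR} precisely when $r=0$.

The following definition is in the spirit of \cite{BK08}.

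\begin{definition}
The holonomy group $\Hol(X)\subset \GL_r$ is the Tannaka group scheme of $\cN$ in the category of semistable reflexive sheaves of slope $0$.
\end{definition}

Our first main result is the analogue of Berger's classification.

\begin{theorem}\label{theo:berger}
Let $X$ be a normal projective globally $F$-split variety. Then $\Hol(X)$ is smooth. Let $W_1,\ldots,W_s$ be the factors of a composition series of $k^r$ under $\Hol(X)^\circ$. The image of $\Hol(X)^\circ$ in $\prod_i\GL(W_i)$ is a product $\prod_i S_i$, where for each $i$ one of the following holds:
\begin{enumerate}
\item $\dim W_i=1$ and $S_i$ is trivial;
\item $S_i=\SL(W_i)$;
\item $S_i=\Sp(W_i)$ for a non-degenerate alternating form on $W_i$.
\end{enumerate}
\end{theorem}

The list has no additional entries in small characteristic. Our second main result is the analogue of the Bochner principle. Parallel frames are replaced by logarithmic ones.

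\begin{theorem}\label{theo:bochner}
Let $X$ be a normal projective globally $F$-split variety. There are a non-empty \'etale $X$-scheme $U$ and units $z_1,\ldots,z_r$ on $U$ such that $\dlog z_1,\ldots,\dlog z_r$ is a basis of $\cN|_U$ with the following properties.
\begin{enumerate}
\item Every pluridifferential form on $X_{sm}$ has constant coefficients in this basis. Taking coefficients gives isomorphisms
\[
H^0(X_{sm},\Omega^{\otimes j})\cong \big((k^r)^{\otimes j}\big)^{\Hol(X)}.
\]
\item The saturated slope $0$ subsheaves of $\cN$ are exactly the subsheaves spanned by the $\Hol(X)$-stable subspaces of $k^r$.
\end{enumerate}
\end{theorem}

There is a quasi-\'etale cover $X'\to X$, which we call the holonomy cover, with $\Hol(X')=\Hol(X)^\circ$. The applications below are stated in terms of it.

\subsection{Differential forms}
For $K$-trivial varieties we recover the two classical non-flat geometries.

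\begin{theorem}\label{theo:ktrivial}
Let $X$ be a normal projective globally $F$-split variety of dimension $n\geq2$ with $K_X$ numerically trivial. Let $X'$ be its holonomy cover.
\begin{enumerate}
\item If $T_{X'}$ is stable, then $\Hol(X)^\circ$ is $\SL_n$ or $\Sp_n$.
\item If $X'_{sm}$ has no non-zero $j$-forms for $0<j<n$, then $T_{X'}$ is stable and $\Hol(X)^\circ=\SL_n$.
\item If $X'_{sm}$ has a non-degenerate $2$-form and no non-zero $1$-forms, then $T_{X'}$ is a direct sum of stable sheaves and $\Hol(X)^\circ$ is the product of the corresponding symplectic groups.
\end{enumerate}
\end{theorem}

In general, symmetric differentials can only exist in the presence of a flat factor.

\begin{theorem}\label{theo:symmetric}
Let $X$ be a normal projective globally $F$-split variety. If $H^0(X_{sm},\Sym^j\Omega)\neq0$ for some $j\geq1$, then the smooth locus of the holonomy cover has a non-zero $1$-form. In particular, a smooth projective globally $F$-regular variety has no non-zero symmetric differentials of positive degree.
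\end{theorem}

\subsection{Crepant covers}
A finite cover $Y\to X$ of normal varieties is crepant if $K_{Y/X}\sim0$. \cite[Theorem 4.10]{JLR} shows that $X$ has finitely many purely inseparable crepant covers of height $1$. The holonomy group gives a Galois correspondence for them.

\begin{theorem}\label{theo:galois}
Let $X$ be a normal projective globally $F$-split variety.
\begin{enumerate}
\item The purely inseparable crepant covers of height at most $1$ correspond bijectively to the subspaces of $\Fp^r$ whose $k$-span is stable under $\Hol(X)$.
\item Suppose that $\Hol(X)$ is connected and that $Y\to X$ is a minimal non-trivial purely inseparable crepant cover, of degree $p^d$. Then $Y$ is induced by a $p$-closed foliation with stable conormal sheaf of rank $d$. Either $d=1$ and $Y\to X$ is a $\mu_p$-torsor in codimension $1$, or the Tannaka group of this sheaf is $\SL_d$ or $\Sp_d$.
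\end{enumerate}
\end{theorem}

We also answer \cite[Question 4.13]{JLR}, in the larger class of globally $F$-split varieties.

\begin{theorem}\label{theo:factor}
Every crepant cover $Z\to X$ of a normal projective globally $F$-split variety factors as $Z\to Z_s\to X$, where $Z\to Z_s$ is purely inseparable and crepant and $Z_s\to X$ is quasi-\'etale. If $X$ is globally $F$-regular, then it has only finitely many crepant covers, and one of them dominates all the others.
\end{theorem}

We do not prove a product decomposition of the variety itself, and Theorem \ref{theo:berger} does not assert that the holonomy group is reductive. We also do not settle the conjectures on rational curves in \cite{JLR}.

\subsection{Summary of paper}
The proofs do not lift $X$ to characteristic $0$. Following the proof of \cite[Theorem 4.10]{JLR}, we turn the largest height $1$ crepant cover into an action of a group scheme $G$ on $k[t_1,\ldots,t_r]/(t_i^p)$. One can think of $G$ as a finite order version of a transitive volume preserving pseudogroup in the sense of \'E.~Cartan.

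The main new point is that the Frobenius splitting forces $G$ to contain a copy of $\mu_p^r$ acting simply transitively. Section \ref{sect:tori} proves the underlying statement about derivations of fields. Section \ref{sect:bochner} applies it to $G$ and deduces Theorem \ref{theo:bochner}. In Section \ref{sect:holonomy} we use centralizers of subgroups of $\mu_p^r$ to show that the connected holonomy group is generated by transvections. This gives Theorems \ref{theo:berger}, \ref{theo:ktrivial} and \ref{theo:symmetric}. Section \ref{sect:covers} treats crepant covers and Section \ref{sect:examples} contains examples.

\section{Background}\label{sect:background}

Throughout, $X$ is a normal projective globally $F$-split variety of dimension $n$ over $k$, with function field $K$. We write $F$ for the absolute Frobenius. Slopes are taken with respect to a fixed ample divisor, or its pullback to a finite cover. Tensor operations and pullbacks of sheaves are always followed by taking double duals.

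\subsection{Sheaves of slope $0$}
Let $\cC$ be the category of reflexive semistable sheaves of slope $0$ on $X$. We use the following results.

\begin{theorem}[{\cite[Sections 3 and 4]{JLR}}]\label{theo:jlr}
\leavevmode
\begin{enumerate}
\item Frobenius pullbacks and tensor products of semistable sheaves on $X$ are semistable.
\item $\cC$ is a Tannakian category over $k$, and the generic stalk $\cE\mapsto\cE_K$ is a fiber functor. Subobjects are the saturated subsheaves of slope $0$.
\item Every quotient of $T_X$ has pseudo-effective first Chern class, and $\cN$ lies in $\cC$. The kernel $\cF$ of $T_X\to Q_{max}$ is a $p$-closed foliation whose Harder--Narasimhan slopes are all positive.
\item The height $1$ cover induced by a $p$-closed foliation is crepant if and only if the normal sheaf of the foliation has numerically trivial first Chern class.
\item If $f:Y\to X$ is a purely inseparable crepant cover, then $f_*\OO_Y$ lies in $\cC$ and $f$ is a composition of height $1$ crepant covers.
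\end{enumerate}
\end{theorem}

Here the cover induced by a foliation with field of first integrals $K_1\supset K^p$ is the normalization of $X$ in $K_1^{1/p}$.

By (1) and (3), the quotients $\Omega^{\otimes j}/\cN^{\otimes j}$ and $\Sym^j\Omega/\Sym^j\cN$ have only negative slopes. Therefore
\begin{equation}\label{eq:sections}
H^0(X_{sm},\Omega^{\otimes j})=H^0(X,\cN^{\otimes j}),\qquad
H^0(X_{sm},\Sym^j\Omega)=H^0(X,\Sym^j\cN).
\end{equation}

\begin{lemma}\label{lemm:nonpositive}
For every finite cover $g:Z\to X$ we have $\mu^{max}(g_*\OO_Z)\leq0$. In particular $\mu^{max}(F^e_*\OO_X)\le 0$.
\end{lemma}

\begin{proof}
Let $\cE$ be the maximal destabilizing subsheaf and let $\mu$ be its slope. Since $Z$ is integral, the multiplication map $\cE\otimes\cE\to g_*\OO_Z$ is non-zero. Its source is semistable of slope $2\mu$, so $2\mu\leq\mu$.
\end{proof}

\subsection{Tannaka groups}\label{sect:tannaka}
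Let $\cA$ be an object of $\cC$. The Tannakian subcategory $\langle\cA\rangle$ that it generates has a fiber functor $\omega$ over $k$ by \cite[Corollaire 6.20]{Del90}. Thus $\langle\cA\rangle$ is the category of representations of a closed subgroup scheme $G\subset\GL(\omega(\cA))$, and $H^0(X,\cE)=\omega(\cE)^G$ for every object $\cE$.

The isomorphisms between $\omega$ and the generic stalk functor form a $G$-torsor $P$ over $K$. A $\overline K$-point of $P$ gives functorial isomorphisms
\begin{equation}\label{eq:compare}
\omega(\cE)\otimes_k\overline K\cong\cE_K\otimes_K\overline K
\end{equation}
compatible with tensor products. The inner form $G^P$ of $G$ acts on all the spaces $\cE_K$, compatibly with morphisms and tensor products. The isomorphisms \eqref{eq:compare} identify this action with that of $G$.

For a vector bundle $\cE$, the map $e\mapsto e^p$ identifies $F^*\cE$ with the image of $(\cE^{\otimes p})^{\mathfrak{S}_p}\to\Sym^p\cE$. This description is preserved by fiber functors. Hence $\langle\cA\rangle$ is closed under $F^*$, and $\omega(F^*\cE)$ is the Frobenius twist $\omega(\cE)^{(1)}$. The isomorphism \eqref{eq:compare} for $F^*\cE$ is the Frobenius twist of the one for $\cE$.

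\subsection{The holonomy cover}
The algebra of functions on the finite group $\Hol(X)/\Hol(X)^\circ$ corresponds to an algebra $\mathcal R$ in $\langle\cN\rangle$. Its trace form is perfect and $H^0(X,\mathcal R)=k$. So $X'=\Spec_X\mathcal R$ is a normal variety and $X'\to X$ is quasi-\'etale. This is the holonomy cover.

Frobenius splittings and Harder--Narasimhan filtrations pull back along quasi-\'etale covers. Thus $X'$ is globally $F$-split and its sheaf $\cN'$ is the pullback of $\cN$. Pushforward identifies $\langle\cN'\rangle$ with the category of $\mathcal R$-modules in $\langle\cN\rangle$, which is the category of representations of $\Hol(X)^\circ$. Hence $\Hol(X')=\Hol(X)^\circ$.

\subsection{Transvections}
Let $W$ be a finite-dimensional $k$-vector space. For $v\in W$ and $\xi\in W^\vee$, write $v\otimes\xi$ for the endomorphism $a\mapsto\xi(a)v$. A subgroup of root type is a group $\{1+c\,v\otimes\xi : c\in k\}$ with $v,\xi\neq0$ and $\xi(v)=0$.

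\begin{theorem}[\cite{McL67}]\label{theo:mclaughlin}
An irreducible subgroup of $\SL(W)$ generated by subgroups of root type is $\SL(W)$ or $\Sp(W)$.
\end{theorem}

McLaughlin's theorem holds over every field other than $\mathbb F_2$, so it applies to $k$.

\section{Tori of derivations}\label{sect:tori}

A split torus in a restricted Lie algebra is a subspace spanned by commuting elements $t$ with $t^{[p]}=t$. In the next proposition the functional $\phi$ plays the role of a Frobenius splitting.

\begin{proposition}\label{prop:torus}
Let $\kappa$ be a separably closed field of characteristic $p$, let $E/\kappa$ be a finite field extension, and let $\phi:E\to\kappa$ be a $\kappa$-linear map with $\phi(1)=1$. Let $\fg$ be a finite-dimensional restricted Lie algebra over $\kappa$. Suppose $\rho:\fg\to\Der_\kappa(E)$ is a restricted homomorphism with $\phi\circ\rho(y)=0$ for all $y\in\fg$. Then for every maximal split torus $\ft\subset\fg$ we have
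\[
E\cdot\rho(\ft)=E\cdot\rho(\fg).
\]
\end{proposition}

\begin{proof}
We first show that for every $D\in\rho(\fg)$ and every $N\geq1$,
\begin{equation}\label{eq:span}
D\in\sum_{i\geq N}E\cdot D^{p^i}.
\end{equation}
Since $\rho(\fg)$ is closed under $p$-th powers, it suffices to treat $N=1$. The $E$-span of $D^p,D^{p^2},\ldots$ is closed under brackets and $p$-th powers. By Jacobson's correspondence \cite{Jac44} it equals $\Der_{E'}(E)$, where $E'=\ker(D^p)$. So we must show that $D$ vanishes on $E'$.

The derivation $D$ preserves $E'$ and is nilpotent there. If it does not vanish on $E'$, there is some $u$ with $Du\neq0$ and $D^2u=0$. Then $D(u/Du)=1$. Applying $\phi$ gives $0=1$. This proves \eqref{eq:span}.

The adjoint action of $\ft$ on $\fg$ is diagonalizable. It therefore suffices to show that $\rho(y)\in E\cdot\rho(\ft)$ for every weight vector $y$. For $t\in\ft$ the bracket $[y,t]$ is a multiple of $y$, so $[y^{[p]},t]=\operatorname{ad}(y)^p(t)=0$.

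Let $\mathfrak s_N$ be the $\kappa$-span of the elements $y^{[p]^i}$ with $i\geq N$, and choose $N\geq1$ with $\mathfrak s_N=\mathfrak s_{N+1}$. Then $\mathfrak s_N$ is abelian and commutes with $\ft$. On $\mathfrak s_N$ the $p$-th power map is $p$-linear and its image spans. Since $\kappa$ is separably closed, such a map has a basis of fixed vectors. Thus $\ft+\mathfrak s_N$ is a split torus, and maximality gives $\mathfrak s_N\subset\ft$. Now \eqref{eq:span} shows that $\rho(y)\in E\cdot\rho(\ft)$.
\end{proof}

\section{The Bochner principle}\label{sect:bochner}

Theorems \ref{theo:berger} and \ref{theo:bochner} are immediate from \eqref{eq:sections} when $r=0$, so we assume $r\geq1$.

\subsection{The group of the maximal height $1$ cover}
Let $K_1$ be the field of first integrals of $\cF$ and put $L=K_1^{1/p}$. Then $[L:K]=p^r$ and $\cN_K$ is spanned by $dK_1$. Let $\cA\subset F_*\OO_X$ be the integral closure of $\OO_X$ in $L$. It lies in $\cC$ by Theorem \ref{theo:jlr}.

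Define $\omega$, $G$ and $P$ as in Section \ref{sect:tannaka}, and set $\fg=\Lie G$ and $V=\omega(\cA)$. The group scheme $G$ acts faithfully on $V$ by algebra automorphisms. We have
\[
V\otimes_k\overline K\cong L\otimes_K\overline K\cong\overline K[t_1,\ldots,t_r]/(t_1^p,\ldots,t_r^p).
\]
So $V$ is a local algebra of length $p^r$, and its maximal ideal $\fm$ satisfies $\dim\fm/\fm^2=r$. Let $G_0\subset G$ be the stabilizer of the closed point of $\Spec V$. It contains the smooth subgroup $G_{red}$.

We do not yet know that $\fg$ spans the tangent space of $\Spec V$, since $G_0$ could a priori be non-reduced. We therefore begin with the infinitesimal homogeneous space $G/G_{red}$. Let $B$ be its coordinate ring, let $\cB$ be the corresponding algebra in $\langle\cA\rangle$, and put $E=\cB_K$.

\begin{lemma}\label{lemm:field}
\leavevmode
\begin{enumerate}
\item $E$ is a purely inseparable field extension of $K$ containing $L$.
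\item There is a morphism $\phi:\cB\to\OO_X$ with $\phi(1)=1$.
\item $\Lie G^P$ spans $\Der_K(E)$ over $E$, and $\dim_E\Der_K(E)=\dim\fg-\dim G\geq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2). The algebra $B$ is finite and local. By \eqref{eq:compare} there is a power $q=p^e$ such that $b^q\in K$ for all $b\in E$. Since $\OO_X$ is saturated in $\cB$, the rule $b\mapsto b^q$ defines a homomorphism of $\OO_X$-algebras $\theta:\cB\to F^e_*\OO_X$.

The image of $\theta$ has non-negative slope because it is a quotient of $\cB$. It has non-positive slope by Lemma \ref{lemm:nonpositive}. Hence $\ker\theta$ is a subobject of $\cB$ in $\cC$. It corresponds to a proper $G$-stable ideal of $B$, which is zero because $G/G_{red}$ is homogeneous. So $\theta$ is injective and $E$ is a subfield of $K^{1/q}$.

Composing $\theta$ with a splitting $F^e_*\OO_X\to\OO_X$ gives $\phi$. The orbit map $G/G_{red}\to\Spec V$ gives a homomorphism $\cA\to\cB$, so $L\subset E$.

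(3). The map $G\to G/G_{red}$ is smooth. So $\fg$ surjects onto the tangent space of $G/G_{red}$, which has dimension $\dim\fg-\dim G$. The module $\Omega_{B/k}$ is free by homogeneity. By Nakayama's lemma, $\Der_k(B)$ is a free $B$-module of rank $\dim\fg-\dim G$ generated by $\fg$. The same statements for $E$ follow from \eqref{eq:compare}.

For the inequality, consider the exact sequence
\[
E\otimes_K\Omega_{K/k}\to\Omega_{E/k}\to\Omega_{E/K}\to0.
\]
The first two terms have dimension $n$. Since $K_1\subset E^p$, the first map kills the $r$-dimensional space $E\otimes\cN_K$. So $\dim_E\Omega_{E/K}\geq r$.
\end{proof}

\subsection{A simply transitive torus}

\begin{theorem}\label{theo:structure}
There is a subgroup scheme $T\cong\mu_p^r$ of $G$ which acts simply transitively on $\Spec V$. Multiplication $G_0\times T\to G$ is an isomorphism of schemes, and $G_0\cong G/T$ is smooth.
\end{theorem}

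\begin{proof}
Let $\kappa$ be the separable closure of $K$. Then $E_\kappa=E\otimes_K\kappa$ and $L_\kappa=L\otimes_K\kappa$ are fields. The map $\phi$ of Lemma \ref{lemm:field} is a morphism in $\langle\cA\rangle$, so $\phi\circ y=0$ for every $y\in\Lie G^P$. Proposition \ref{prop:torus} gives a split torus $\ft\subset(\Lie G^P)\otimes_K\kappa$ spanning $\Der_\kappa(E_\kappa)$. By Lemma \ref{lemm:field}(3),
\[
\dim\ft\geq\dim\fg-\dim G\geq r.
\]

On the other hand, $\ft$ acts faithfully on $L_\kappa$. This action is a grading by $\Fp^{\dim\ft}$. The degrees that occur form a subgroup because $L_\kappa$ is a field, and by faithfulness this subgroup is everything. Thus $p^{\dim\ft}\leq[L_\kappa:\kappa]=p^r$. We conclude that
\begin{equation}\label{eq:dimensions}
\dim\ft=\dim\fg-\dim G=r.
\end{equation}
Every degree contains a unit. So a non-zero element of $\ft\otimes\overline K$ multiplies some unit by a non-zero scalar, and it cannot vanish at the closed point of $\Spec(L\otimes_K\overline K)$.

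Consider the $r$-tuples of commuting elements $y_i\in\fg$ with $y_i^{[p]}=y_i$ which map to a basis of $(\fm/\fm^2)^\vee$. They form a locally closed subscheme of $\fg^r$. We have just seen that it has a $\overline K$-point, so it has a $k$-point. Such a point defines a homomorphism $T=\mu_p^r\to G$ whose orbit map $T\to\Spec V$ is bijective on tangent spaces. The orbit map is then a closed immersion between schemes of length $p^r$, hence an isomorphism.

Simple transitivity implies that $T$ is a subgroup scheme and that $G_0\times T\to G$ is an isomorphism. Finally, \eqref{eq:dimensions} gives $\dim\Lie G_0=\dim\fg-r=\dim G=\dim G_0$. So $G_0$ is smooth.
\end{proof}

We fix $T$ and let $M=\Fp^r$ be its character group, with standard basis $e_1,\ldots,e_r$. The orbit map gives identifications
\[
V=k[M]=\bigoplus_{a\in M}k\cdot x^a,\qquad W:=\fm/\fm^2=M\otimes k,
\]
where $a\in M$ corresponds to the class of $x^a-1$. Let $H\subset\GL(W)$ be the image of $G_0$. It is a smooth group.

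\subsection{Logarithmic frames}

\begin{lemma}\label{lemm:holonomy}
The sheaf $\cN$ lies in $\langle\cA\rangle$ and $\omega(\cN)=W^{(1)}$. In the basis $e_1,\ldots,e_r$ we have $\Hol(X)=H^{(1)}$, the image of $H$ under the Frobenius map of $\GL_r$. In particular $\Hol(X)$ is smooth.
\end{lemma}

\begin{proof}
Let $\cI$ be the kernel of the algebra map $F^*\cA\to\OO_X$ given by $b\otimes1\mapsto b^p$. Then $\omega(\cI)=\fm^{(1)}$. At the generic point this algebra map is the multiplication $K_1\otimes_{K^p}K\to K$, so $(\cI/\cI^2)_K=\Omega_{K_1/K^p}\otimes_{K_1}K=\cN_K$. Thus the map
\begin{equation}\label{eq:d}
F^*\cA\to\cN,\qquad b\otimes1\mapsto d(b^p),
\end{equation}
where $d$ is the exterior derivative on $X$, induces a morphism $\cI/\cI^2\to\cN$ in $\cC$ which is generically an isomorphism. Such a morphism is an isomorphism. Hence $\omega(\cN)=W^{(1)}$.

The group $\Hol(X)$ is the image of $G$ in $\GL(W^{(1)})$. The subgroup $T$ is killed by Frobenius, so it acts trivially on $V^{(1)}$. Since $G=G_0\cdot T$, the image of $G$ equals that of $G_0$, which is $H^{(1)}$.
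\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:bochner}]
The $K$-scheme $P/T$ is a form of $G/T$, so it is smooth and non-empty. It therefore has a point over a finite separable extension $K'/K$. The fiber over this point is a $T$-torsor $P'\subset P_{K'}$.

The field $L'=L\otimes_KK'$ is the twist of $V$ by $P'$. Since $T$ is commutative, $L'$ inherits an $M$-grading with one-dimensional pieces. Choose a non-zero $\zeta_i\in L'$ of degree $e_i$ and put $z_i=\zeta_i^p\in K'$.

Consider the isomorphisms \eqref{eq:compare} given by a $\overline K$-point of $P'$. The isomorphism for $\cA$ respects the gradings. So it sends $x^{e_i}$ to $c_i\zeta_i$ for some $c_i\in\overline K$, and the relation $(x^{e_i})^p=1$ gives $c_i^pz_i=1$. By \eqref{eq:d}, the isomorphism for $\cN$ sends the $i$-th basis vector of $W^{(1)}$ to
\[
c_i^p\,dz_i=\dlog z_i.
\]
Thus these forms are a basis of $\cN_K\otimes K'$.

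The isomorphisms \eqref{eq:compare} are functorial and respect tensor products. So in this basis the global sections of $\cN^{\otimes j}$ are exactly the $\Hol(X)$-invariant tensors with coefficients in $k$. Likewise the subobjects of $\cN$ are spanned by the stable subspaces of $k^r$. We conclude by \eqref{eq:sections}, taking for $U$ a sufficiently small model of $K'$.
\end{proof}

\section{Holonomy groups}\label{sect:holonomy}

By Lemma \ref{lemm:holonomy}, raising coordinates to the $p$-th power carries $(H,W)$ to $(\Hol(X),k^r)$. This operation preserves all the assertions of this section, so we may work with $H$.

\subsection{Generation by transvections}

\begin{proposition}\label{prop:transvections}
The group $H^\circ$ is generated by closed connected subgroups $\Gamma_m$, indexed by the non-zero $m\in M$, such that every element of $\Gamma_m$ has the form $1+m\otimes\xi$ with $\xi(m)=0$.
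\end{proposition}

\begin{proof}
Let $T_m\subset T$ be the kernel of the character $m$, and let $Z_m$ be its centralizer in $G$. Then $T\subset Z_m$ and $Z_m\cap G_0\cong Z_m/T$. Put $U_m=(Z_m\cap G_0)^\circ$, and let $\Gamma_m$ be its image in $H$.

We first show that $U_m$ is smooth. The group scheme $T_m$ is linearly reductive and $G/T$ is smooth. So the fixed scheme $(G/T)^{T_m}$ is smooth by \cite[Proposition A.8.10]{CGP15}. A point $gT$ with values in a $k$-algebra is fixed exactly when $g^{-1}T_mg\subset T$. Conjugation then defines a homomorphism $T_m\to T$. Homomorphisms of diagonalizable groups are locally constant in families, so the locus where this homomorphism is the inclusion is open. This locus is $Z_m/T$, which is therefore smooth.

Next we show that the $U_m$ generate $G_0^\circ$. The Lie algebra of $Z_m$ is the sum of the $T$-weight spaces of $\fg$ with weight in $\Fp m$. So these Lie algebras span $\fg=\Lie T\oplus\Lie G_0$. Since $\Lie Z_m=\Lie T\oplus\Lie U_m$, the spaces $\Lie U_m$ span $\Lie G_0$. The smooth connected subgroup generated by the $U_m$ thus has the same dimension as $G_0$, and so equals $G_0^\circ$.

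It remains to compute the action of $g\in U_m(k)$. Put $y=x^m$. Since $g$ commutes with $T_m$, it preserves each subspace $x^ak[y]$ of $V$. So $g(x^a)=x^af_a(y)$ for a polynomial $f_a$, and $f_a(1)=1$ because $g$ preserves $\fm$. On $W$ this gives
\[
g(a)=a+f_a'(1)\,m.
\]
Hence $g=1+m\otimes\xi$ for some $\xi$, and $g(m)=c(g)m$ for a character $c$ of $U_m$.

We must show that $c=1$. A Frobenius splitting restricts to a morphism $\cA\to\OO_X$. This gives a $G$-invariant functional $\psi:V\to k$ with $\psi(1)=1$. By $T$-invariance, $\psi(x^a)=0$ for $a\neq0$. Thus $\psi$ takes the value $1$ on
\[
(y-1)^{p-1}=1+y+\cdots+y^{p-1}.
\]
Since $(y-1)^p=0$, the element $g$ multiplies $(y-1)^{p-1}$ by $c(g)^{p-1}$. So $c^{p-1}=1$, and $c=1$ because $U_m$ is connected.
\end{proof}

\begin{corollary}\label{coro:rational}
Every non-trivial simple $H^\circ$-submodule $W'\subset W$ is spanned by elements of $M$.
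\end{corollary}

\begin{proof}
If $\Gamma_m$ acts non-trivially on $W'$, then $m\in W'$. The span of these elements $m$ is non-zero and is preserved by all the generating subgroups. So it equals $W'$.
\end{proof}

\subsection{The classification}

\begin{lemma}\label{lemm:classical}
Let $S\subset\SL(W')$ be a smooth connected closed subgroup acting irreducibly. If $\Lie S$ contains an endomorphism of rank $1$, then $S$ is $\SL(W')$ or $\Sp(W')$.
\end{lemma}

\begin{proof}
The group $S$ is non-trivial and semisimple. The rank $1$ elements form a non-empty closed $S$-stable subset of $\mathbb P(\Lie S)$. So a Borel subgroup fixes one of its points $[v\otimes\xi]$. Then $v$ and $\xi$ are highest weight vectors of $W'$ and its dual. If $\lambda^+$ and $\lambda^-$ are the highest and lowest weights of $W'$, it follows that $\beta=\lambda^+-\lambda^-$ is a root and that $\xi(v)=0$.

The root subgroup of $\beta$ acts by operators $1+\sum_{j\geq1}c^jA_j$, where $A_j$ raises weights by $j\beta$. All weights of $W'$ lie between $\lambda^-$ and $\lambda^+$, and these two have multiplicity one. So $A_j=0$ for $j\geq2$, and $A_1$ is a non-zero multiple of $v\otimes\xi$. Thus $S$ contains a subgroup of root type.

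Its conjugates generate a normal subgroup $S'$. By Clifford's theorem and the connectedness of $S$, the $S'$-module $W'$ is a direct sum of isomorphic simple modules. There is only one summand, because $S'$ contains an element $g$ with $g-1$ of rank $1$. By Theorem \ref{theo:mclaughlin}, $S'$ is $\SL(W')$ or $\Sp(W')$. Both groups have finite index in their normalizer in $\SL(W')$, so $S=S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:berger}]
Smoothness is part of Lemma \ref{lemm:holonomy}. Let $0=W^0\subset\cdots\subset W^s=W$ be a composition series for $H^\circ$. Let $S_i$ be the image of $H^\circ$ in $\GL(W_i)$, where $W_i=W^i/W^{i-1}$.

Fix a non-zero $m\in M$, and let $i$ be the least index with $m\in W^i$. For $j>i$, the group $\Gamma_m$ acts trivially on $W_j$ because $m\in W^{j-1}$. For $j<i$ and $g\in\Gamma_m$ we have $(g-1)W^j\subset W^j\cap km=0$. So each $\Gamma_m$ acts non-trivially on at most one factor. By Proposition \ref{prop:transvections}, the image of $H^\circ$ is the full product $\prod_iS_i$, and $S_i\subset\SL(W_i)$.

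If $S_i$ is trivial then $\dim W_i=1$. Otherwise some $\Gamma_m$ has non-trivial image in $S_i$. This image is a positive-dimensional subgroup of the vector group $\{1+\overline m\otimes\xi:\xi(\overline m)=0\}$, where $\overline m$ is the class of $m$ in $W_i$. Its Lie algebra contains an element of rank $1$, so Lemma \ref{lemm:classical} applies.
\end{proof}

\subsection{Differential forms}

\begin{proof}[Proof of Theorem \ref{theo:ktrivial}]
We may replace $X$ by $X'$, so that $H$ is connected. Since $K_X$ is numerically trivial, we have $Q_{max}=T_X$ and $r=n$.

(1) Stability means that $W$ is simple. As $n\geq2$, the claim follows from Theorem \ref{theo:berger}.

(2) The group $H$ is generated by unipotent elements, so it has no non-trivial characters. A submodule of $W$ of dimension $j$ therefore gives an invariant of $\wedge^jW$, and hence a non-zero $j$-form. So $W$ is simple. If $H=\Sp_n$ then there is a non-zero $2$-form. This forces $n=2$, where $\Sp_2=\SL_2$.

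(3) The $2$-form gives an invariant non-degenerate alternating form $b$ on $W$. If $g=1+m\otimes\xi\neq1$ preserves $b$, then the image of $g-1$ is orthogonal to its kernel. So $\xi$ is proportional to $b(m,-)$.

Let $W'$ be a simple submodule. It is non-trivial because there are no $1$-forms. Some such $g$ therefore acts non-trivially on $W'$, which gives $m\in W'$ and $b(m,W')\neq0$. By simplicity $b|_{W'}$ is non-degenerate, and $W=W'\oplus W'^\perp$. Repeating the argument inside $W'^\perp$, we write $W$ as a direct sum of simple symplectic modules. Theorem \ref{theo:berger} shows that $H$ is the product of their symplectic groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:symmetric}]
By \eqref{eq:sections} there is a non-constant $H^\circ$-invariant polynomial $f\in\Sym W$. After extracting roots, we may assume that $f$ is not a $p$-th power. We must show that $W^{H^\circ}\neq0$.

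For $\xi\in W^\vee$, let $D_\xi$ be the derivation of $V$ with $D_\xi(x^a)=\xi(a)x^a$. These derivations form $\Lie T$. The weight $m$ part of $\fg\subset\Der_k(V)$ is $\{x^mD_\xi:\xi\in R_m\}$ for some subspace $R_m\subset W^\vee$. Hence $\Lie G_0$ is spanned by the derivations $(x^m-1)D_\xi$ with $m\neq0$ and $\xi\in R_m$. Such a derivation acts on $W$ as $m\otimes\xi$. Put $R=\sum_{m\neq0}R_m$. Its annihilator $R^\perp\subset W$ is the subspace killed by $\Lie G_0$, so it is $H$-stable.

The endomorphism $m\otimes\xi$ acts on $\Sym W$ as $m\,\partial_\xi$, where $\partial_\xi$ is the directional derivative. Invariance of $f$ gives $\partial_\xi f=0$ for all $\xi\in R$. Since $f$ is not a $p$-th power, $R\neq W^\vee$. So $R^\perp$ contains a simple $H^\circ$-submodule $W'$.

Suppose that $W'$ is non-trivial. By Corollary \ref{coro:rational} it is spanned by elements $a\in M\cap R^\perp$. For each such $a$, the monomial $x^a$ is a simultaneous eigenvector of $\fg$. There are finitely many simultaneous eigenspaces of $\fg$ in $V$, and each is a line because $\fg\supset\Lie T$. The connected group $G_0^\circ$ permutes these lines, so it preserves $k\cdot x^a$. It also preserves $\fm$, so it fixes $x^a$. Thus $H^\circ$ acts trivially on $W'$, a contradiction. Hence $W'$ is trivial, and it gives a non-zero $1$-form on $X'_{sm}$.

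A smooth projective globally $F$-regular variety is simply connected and has no non-zero $1$-forms (see \cite[Section 5.1]{JLR} and the references there). By purity it is its own holonomy cover, and the last assertion follows.
\end{proof}

\section{Crepant covers}\label{sect:covers}

\subsection{Purely inseparable crepant covers}

\begin{proof}[Proof of Theorem \ref{theo:galois}]
(1) By Theorem \ref{theo:jlr}, the covers in question correspond to the subobjects of $\cN$ whose annihilator in $T_X$ is a $p$-closed foliation. By Theorem \ref{theo:bochner}, a subobject is spanned by a $\Hol(X)$-stable subspace $W'\subset k^r$ in the frame $\dlog z_i$.

Being a $p$-closed foliation can be tested over the separable extension $K'$. Extend $z_1,\ldots,z_r$ to a $p$-basis $z_1,\ldots,z_n$ of $K'$, and let $\delta_1,\ldots,\delta_n$ be dual to the forms $\dlog z_i$. These derivations commute, and $(\sum a_i\delta_i)^p=\sum a_i^p\delta_i$ for $a_i\in k$. The annihilator of $W'$ is spanned by such constant combinations. So it is always a foliation, and it is $p$-closed exactly when $W'$ is defined over $\Fp$.

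(2) A minimal cover has height $1$ by Theorem \ref{theo:jlr}(5). So it corresponds to a minimal non-zero stable subspace $W'$ defined over $\Fp$, and $\dim W'=d$. Let $W''\subset W'$ be a simple submodule.

If $W''$ is non-trivial, it is defined over $\Fp$ by Corollary \ref{coro:rational}. Then $W'=W''$, and $\Hol(X)$ acts on it through $\SL_d$ or $\Sp_d$ by Theorem \ref{theo:berger}.

Suppose that $W''$ is trivial. The invariants of $k^r$ are the global $1$-forms $\sum a_i\dlog z_i$ on $X_{sm}$. These forms are closed, and the Cartier operator sends such a form to the global form $\sum a_i^{1/p}\dlog z_i$. So the space of invariants is defined over $\Fp$. By minimality $W'$ is a line, spanned by a global form $\eta$ fixed by the Cartier operator. \'Etale locally we have $\eta=\dlog u$ for a unit $u$, which is unique up to $p$-th powers. The covers obtained by adjoining $u^{1/p}$ glue to a $\mu_p$-torsor over $X_{sm}$. It is smooth over the locus where $\eta\neq0$, and so agrees with $Y$ there. The complement of this locus has codimension at least $2$, since $\eta$ generates a subobject of $\cN$.
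\end{proof}

\subsection{General crepant covers}

\begin{proof}[Proof of Theorem \ref{theo:factor}]
Let $g:Z\to X$ be crepant. By duality for finite morphisms, $g_*\OO_Z$ is self-dual, so it has slope $0$. By Lemma \ref{lemm:nonpositive} it lies in $\cC$.

Let $h:Z_s\to X$ be the normalization of $X$ in the separable closure of $K$ in $k(Z)$. For $q=p^e$ sufficiently large we have $k(Z_s)=K\cdot k(Z)^q$. Consider the morphism
\[
F^{e*}g_*\OO_Z\to g_*\OO_Z,\qquad b\otimes1\mapsto b^q.
\]
Its image in $\cC$ is the saturated subsheaf with generic stalk $k(Z_s)$, which is $h_*\OO_{Z_s}$. Thus $h_*\OO_{Z_s}$ lies in $\cC$.

The trace form gives a morphism from $h_*\OO_{Z_s}$ to its dual. It is generically an isomorphism by separability, so it is an isomorphism in $\cC$. Hence $h$ is quasi-\'etale. It follows that $K_{Z/Z_s}\sim K_{Z/X}\sim0$.

Now suppose that $X$ is globally $F$-regular. Then $\pi_1^{et}(X_{sm})$ is finite and every quasi-\'etale cover of $X$ is globally $F$-regular (see \cite[Section 4.4]{JLR}). Each such cover has finitely many purely inseparable crepant covers, all dominated by its superior cover (\cite[Theorems 1.6 and 1.7]{JLR}). This proves finiteness. Let $\widetilde X$ be the largest quasi-\'etale cover of $X$. The normalized base change of $Z\to Z_s$ to $\widetilde X$ is purely inseparable and crepant. So the superior cover of $\widetilde X$ dominates $Z$.
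\end{proof}

\section{Examples}\label{sect:examples}

We finish by computing the holonomy groups of the two families of globally $F$-regular varieties studied in \cite[Section 7]{JLR}.

\begin{example}
Let $X$ be a normal projective toric variety. The proof of \cite[Proposition 7.1]{JLR} shows that $\cN$ is a free sheaf. It is generated by the logarithmic derivatives of the characters whose order along every boundary divisor is divisible by $p$. Thus $\Hol(X)$ is trivial, and the functions $z_i$ can be taken to be characters.
\end{example}

\begin{example}
Let $p$ be odd and let $n\geq3$ with $p\mid n+1$. Let $X$ be Koll\'ar's cover $y^p=f$ of $\mathbb P^n$, where $f$ is a general form of degree $n+1$. By \cite[Example 7.3]{JLR}, $X$ is globally $F$-regular and $Q_{max}$ is stable of rank $n-1$. Moreover, $Q_{max}$ is pulled back from a sheaf on $\mathbb P^n$ whose Frobenius pullbacks have no sections in their $j$-th exterior powers for $1\leq j\leq n-2$. So $\wedge^jQ_{max}$ has no sections in this range.

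The smooth locus of $X$ is universally homeomorphic to the complement of a finite set in $\mathbb P^n$. It is thus simply connected, and $\Hol(X)$ is connected. Theorem \ref{theo:berger} now gives $\Hol(X)=\SL_{n-1}$. The pluridifferential forms on $X_{sm}$ are therefore the tensor invariants of $\SL_{n-1}$. In particular they exist exactly in the degrees divisible by $n-1$.
\end{example}

\begin{question}
Does $\Sp_{2d}$ with $d\geq2$ occur as a holonomy factor of a projective globally $F$-regular variety?
\end{question}

\begin{thebibliography}{GGK19}

\bibitem[Bea83]{Bea83} A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem[Ber55]{Ber55} M.~Berger, \emph{Sur les groupes d'holonomie homog\`ene des vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes}, Bull. Soc. Math. France \textbf{83} (1955), 279--330.

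\bibitem[BK08]{BK08} V.~Balaji and J.~Koll\'ar, \emph{Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 183--211.

\bibitem[CGP15]{CGP15} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, second edition, Cambridge University Press, 2015.

\bibitem[Del90]{Del90} P.~Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift, Vol.~II, Birkh\"auser, 1990, 111--195.

\bibitem[GGK19]{GGK19} D.~Greb, H.~Guenancia and S.~Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. \textbf{23} (2019), 2051--2124.

\bibitem[Jac44]{Jac44} N.~Jacobson, \emph{Galois theory of purely inseparable fields of exponent one}, Amer. J. Math. \textbf{66} (1944), 645--648.

\bibitem[JLR]{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

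\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[McL67]{McL67} J.~McLaughlin, \emph{Some groups generated by transvections}, Arch. Math. \textbf{18} (1967), 364--368.

\bibitem[MS87]{MS87} V.~B.~Mehta and V.~Srinivas, \emph{Varieties in positive characteristic with trivial tangent bundle}, Compositio Math. \textbf{64} (1987), 191--212.

\bibitem[PZ]{PZ} Zs.~Patakfalvi and M.~Zdanowicz, \emph{The weak Beauville--Bogomolov decomposition in characteristic $p\geq0$}, arXiv:1912.12742.

\bibitem[Zha26]{Zha26} Y.~Zhang, \emph{A criterion for associated bundles and the weak Beauville--Bogomolov decomposition}, arXiv:2608.10219.

\end{thebibliography}
\end{document}
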